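\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{^{\intercal}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}

\title{When the Loyfer--Linial Linear Programs Beat Delsarte's Bound,\\ and When They Do Not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Loyfer and Linial introduced a hierarchy of linear programs for binary linear codes, with two possible objective functions, and proved that it is at least as strong as Delsarte's LP. We compare its exponent with the exact exponent of Delsarte's LP at relative distance $\delta$.

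With the objective that bounds $|\mathcal C|^r$, every fixed level $r\ge2$ is exponentially stronger than Delsarte's LP for $0.091\le\delta\le0.292$. This does not extend to all distances: for small $\delta$, depending on $r$, the two exponents are exactly equal. Level $\lambda n$ is exponentially stronger for every $\delta\in(0,1/2)$ and every $\lambda>0$.

With the objective that bounds $|\mathcal C|$, level $r$ gains at most a factor of $2^r-1$. For $\delta\le\frac12-\frac1\pi$ it gains an exponential factor if and only if $r=\Omega(n)$.
\end{abstract}

\section{Introduction}

How large can the rate of a binary linear code of relative distance $\delta$ be? The strongest upper bounds in the literature come from Delsarte's linear program \cite{Del}. The bounds that McEliece, Rodemich, Rumsey and Welch \cite{MRRW} derived from it were improved in 2026 \cite{OAI,AG,GJL}, and Salmon \cite{Sal1,Sal2} then computed the exact exponent of the program. Further progress therefore needs a stronger relaxation.

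Loyfer and Linial \cite{LL} proposed one for linear codes. Its $r$-th level describes $r$-tuples of codewords. Their main theorem says that every level gives a valid bound, that the bound does not increase with $r$, and that $r=1$ is Delsarte's LP. They left open whether the hierarchy gains anything in the exponent. We show that the answer depends on the distance, the level and the objective.

Consider first the objective that bounds $|\mathcal C|^r$. The second level already has a smaller exponent than Delsarte's LP throughout $0.091\le\delta\le0.292$. It is natural to expect the same for all $\delta$, but this is false: for every fixed $r$ and all small $\delta$, level $r$ has exactly Delsarte's exponent (Theorem \ref{thm:fixed}). If $r$ is an arbitrarily small constant fraction of $n$, there is an exponential gain at every distance (Theorem \ref{thm:linear}). In particular, the rate of binary linear codes is strictly below Salmon's bound for all $0<\delta<1/2$.

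The principal objective of \cite{LL}, which bounds $|\mathcal C|$ itself, behaves differently, although the two objectives are close in the experiments reported there. No level $r=o(n)$ changes the exponent, and for $\delta\le\frac12-\frac1\pi$ every linear level does (Theorem \ref{thm:obj}).

The upper bounds rest on two facts. (i) A nearly optimal solution of Delsarte's LP has an oscillating weight distribution, or an oscillating dual weight distribution. (ii) Closure under addition, together with the partial Fourier constraints, rules out this oscillation. The lower bounds come from constructions of feasible solutions.

We do not compute the size of the gains. We also do not decide what fixed levels do at the remaining distances, or whether the threshold for ``small $\delta$'' can be taken independent of $r$.

\subsection{Related Work}

Coregliano, Jeronimo and Jones \cite{CJJ1} introduced a closely related hierarchy without the partial Fourier constraints. They later proved that both hierarchies are exact at level $n$ \cite{CJJ2}. Dual solutions for the higher levels were constructed in \cite{LL2,CJJLL}. These match known bounds, at least to leading order, but do not improve on Delsarte's LP.

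The work closest to ours in technique is Salmon's \cite{Sal2}. The obstacle problem of Section \ref{sec:delsarte}, and the fact that it gives Delsarte's exponent, are his. The mass estimate in Proposition \ref{prop:h} also follows \cite{Sal1,Sal2}; for its sphere packing counterpart see \cite[Chapter 1]{OAI}. We derive the exponent again because we need certificates that can be perturbed. We build them by the method of De Angelis \cite{DA} and Bergweiler and Eremenko \cite{BE} for producing polynomials with positive coefficients, and multiply by a linear function of the weight as in \cite{MRRW}.

Section \ref{sec:lin} uses Weyl differencing in the form familiar from the Gowers norms \cite{Gow}. Section \ref{sec:small} starts from an analogue of Kirkwood's superposition approximation \cite{Kir}, and corrects it using an uncertainty estimate in the spirit of \cite{DS}.

\subsection{Organization of this Paper}

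Section \ref{sec:prelim} fixes notation. Section \ref{sec:results} recalls the LPs and states the theorems. Section \ref{sec:delsarte} analyzes Delsarte's LP. The exponential gains are proved in Section \ref{sec:gap}, and the equality at small distances in Section \ref{sec:small}. The appendix contains the proofs of four analytic lemmas and one numerical inequality.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{General}
Logarithms are natural unless a base is shown, and $x^+=\max(x,0)$. We fix $\delta\in(0,1/2)$, put $d=\lceil\delta n\rceil$, and let $n\to\infty$. All estimates are uniform over feasible solutions. We use standard facts on subharmonic functions, for which see \cite{Ran}.

\subsection{The Boolean Hypercube}
Let $|x|$ be the Hamming weight of $x\in\F^n$, and let $\chi_\xi(x)=(-1)^{\langle \xi,x\rangle}$. For a function $f$ on $\F^n$ put $\hat f(\xi)=2^{-n}\sum_x f(x)\chi_\xi(x)$. We write $\overline f(w)$ for the mean of $f$ over the vectors of weight $w$. A function $\psi$ on $\F$ is written as the pair $(\psi(0),\psi(1))$.

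The \emph{enumerator} of a function $g$ of the weight is $\sum_x g(x)z^{|x|}$. For a polynomial $H=\sum_wH_wz^w$ of formal degree $n$, let
\[
H^*(z)=(1+z)^nH\Big(\frac{1-z}{1+z}\Big),\qquad \langle H,f\rangle=\sum_wH_w\overline f(w).
\]
If $H$ is the enumerator of $g$, then $H^*$ is the enumerator of $2^n\hat g$. Parseval's identity reads
\begin{equation}\label{eq:mac}
\langle H,f\rangle=\langle H^*,\hat f\rangle .
\end{equation}

\subsection{Delsarte's Cone}
Let $K$ be the cone of functions $f$ on $\F^n$ with $f\ge0$, $\hat f\ge0$, and $f(x)=0$ for $0<|x|<d$. Delsarte's LP maximizes $\sum f$ over $f\in K$ with $f(0)=1$. A \emph{positive functional} is a nonnegative combination of the maps $f\mapsto f(x)$ and $f\mapsto\hat f(\xi)$.

\section{The Strength of the Linear Programs}\label{sec:results}

For a function $F$ on $\F^{r\times n}$ and $S\subset[r]$, let $\mathcal F_S(F)$ be its Fourier transform in the rows indexed by $S$.

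\begin{definition}[\cite{LL}]
A function $F:\F^{r\times n}\to\R$ is \emph{feasible at level $r$} if
\begin{align*}
&F(0)=1,\tag{$C1$}\\
&\mathcal F_S(F)\ge0\quad\text{for all }S\subset[r],\tag{$C2$}\\
&F(x_1,\dots,x_r)=0\quad\text{if }0<|x_1|<d,\tag{$C3$}\\
&F(TX)=F(X)\quad\text{for all }T\in\GL(r,2).\tag{$C4$}
\end{align*}
Over feasible $F$, let $L_r=\max\sum_xF(x,0,\dots,0)$ and $L_r'=\max\sum_XF(X)$.
\end{definition}

Thus $L_r$ is the value of $\mathsf{DelsarteLin}(r,n,d)$ in \cite{LL}, and $L'_r$ is the value of its variant with the objective $(Obj')$. Every linear code $\mathcal C$ of distance at least $d$ has $|\mathcal C|\le L_r$ and $|\mathcal C|^r\le L_r'$. Moreover $L_{r+1}\le L_r$, and $L_1=L_1'$ is Delsarte's bound \cite[Theorem 1]{LL}. Put
\[
\cR_r(\delta)=\limsup_{n\to\infty}\frac1{rn}\log_2L_r' .
\]

\begin{theorem}[Fixed levels]\label{thm:fixed}
Let $r\ge2$.
\begin{enumerate}
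\item $\cR_r(\delta)<\cR_1(\delta)$ for every $0.091\le\delta\le0.292$.
\item There is $\delta_r>0$ such that $\cR_r(\delta)=\cR_1(\delta)$ for every $0<\delta<\delta_r$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Linear levels]\label{thm:linear}
For every $\delta\in(0,1/2)$ and $\lambda>0$ there is $\gamma>0$ such that, for all large $n$ and all $r\ge\lambda n$,
\[
(L_r')^{1/r}\le2^{(\cR_1(\delta)-\gamma)n}.
\]
\end{theorem}

\begin{theorem}[The principal objective]\label{thm:obj}\hfill
\begin{enumerate}
\item For all $r,n,d$ we have $L_r\ge1+(L_1-1)/(2^r-1)$.
\item For every $0<\delta\le\frac12-\frac1\pi$ and $\lambda>0$ there is $\gamma>0$ such that $L_r\le2^{(\cR_1(\delta)-\gamma)n}$ for all large $n$ and all $r\ge\lambda n$.
\end{enumerate}
\end{theorem}

The experiments in \cite{LL} found second-level gains of up to about $2.5$. By Theorem \ref{thm:obj}, the ratio $L_1/L_2$ never reaches $3$. In the rest of this section we prove the first part of that theorem and record some elementary operations on solutions.

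\subsection{On the objective function}

\begin{proof}[Proof of Theorem \ref{thm:obj}(1)]
Let $f$ be optimal for Delsarte's LP, and put
\[
F(X)=\frac1{2^r-1}\sum_{0\ne a\in\F^r}\ \sum_{x\in\F^n}f(x)\,\mathbf 1[X=ax\tr].
\]
It satisfies $(C1)$, $(C3)$ and $(C4)$, and has the stated value. For $(C2)$, split $a=(a',a'')$ into its coordinates inside and outside $S$. A term with $a''=0$ has a nonnegative partial transform because $\hat f\ge0$. For fixed $a''\neq0$ and $x$, the terms with all choices of $a'$ together contribute, at the frequencies $(\xi_i)_{i\in S}$, a nonnegative multiple of $f(x)\prod_{i\in S}(1+\chi_{\xi_i}(x))\ge0$.
\end{proof}

\subsection{On conditioning}\label{sec:cond}

Call $F$ \emph{admissible} if it satisfies $(C2)$--$(C4)$. The following facts are immediate from the definition.

Single out one row, transform any of the other rows, and then fix all the other rows. The resulting function of the remaining row lies in $K$. In particular, for $r=2$, applying a positive functional in one row gives an element of $K$.

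Summing over a row, or setting it to zero, preserves admissibility. Let $m_j$ be the sum of $F$ over its first $j$ rows, with the other rows zero. Then $m_{j+1}\le L_{r-j}m_j$ and $m_{j+2}\le L_2'm_j$. Hence
\begin{equation}\label{eq:submult}
L'_r\le L_1L_2\cdots L_r\le L_1^r,\qquad L_r'\le L_2'L_1^{r-2}.
\end{equation}

Finally, setting a column to zero gives a feasible solution of length $n-1$. Since $\hat F\ge0$, the two objectives drop by factors of at most $2$ and $2^r$, respectively. So in proving upper bounds we may assume that $n$ is divisible by any fixed integer.

\section{On Delsarte's Exponent}\label{sec:delsarte}

The four lemmas of this section are proved in Appendix \ref{app:proofs}.

\subsection{An obstacle problem}

A \emph{potential} is a continuous subharmonic function $v$ on $\C$ that is harmonic off the unit circle and the imaginary axis, and satisfies
\[
v(z)=v(-z)=v(\bar z)=\log|z|+v(1/z).
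\]
Its dual $v^*(z)=\log|1+z|+v(\frac{1-z}{1+z})$ is again a potential. We also use the coordinates
\[
s=\frac{z-1/z}{2i},\qquad V(s)=2v(z)-\log|z|.
\]
The right half-disc becomes the upper half-plane, $e^{i\theta}$ becomes $\sin\theta$, real $z$ become imaginary $s$, and $z\mapsto\frac{1-z}{1+z}$ becomes $s\mapsto-1/s$. Up to a constant, $V(s)=\int\log|s-s'|\,d\mu(s')$ for an even probability measure $\mu$ on $\R$. In particular, $V$ is concave on every real interval that misses the support of $\mu$.

For $0<R<1$ put $c=(1-R)\log2$. Let $u_R$ be the supremum of all subharmonic functions $v\le(\log|z|)^++O(1)$ with
\begin{equation}\label{eq:obstacle}
v(e^{i\theta})\le0,\qquad v(iy)\le\tfrac12\log(1+y^2)-c\qquad(\theta,y\in\R).
\end{equation}

\begin{lemma}\label{lem:angle}
Let $v$ be continuous on the closed unit disc, subharmonic inside, and harmonic off the imaginary axis, with $v(z)=v(-z)=v(\bar z)$. If $v(te^{i\theta})$ is nonincreasing in $\theta\in[0,\pi/2]$ for $t=1$, then it is so for every $t\le1$.
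\end{lemma}

\begin{lemma}\label{lem:u}
The function $u_R$ is a potential, and $u_R^*=u_{1-R}+R\log2$. Put $p_R=1-2^{R-1}$.
\begin{enumerate}
\item We have $u_R(z)\ge\log|1-p_R+p_Rz|$, with equality at $z=0$ and $z=1$.
\item On $[0,\pi/2]$, the function $u_R(e^{i\theta})$ is nonincreasing and vanishes exactly on an interval $[0,\theta_R]$. If $R\ge1/2$ then $\theta_R=\pi/2$. If $R<1/2$ then $\sin\theta_R\ge4^R-1$ and $\cos\theta_R\ge2^{1-2R}-1$.
\item We have $u_R(z)\le u_R(|z|)$, and $u_R(t)$ is strictly convex in $\log t$ for $0<t<1$.
\item The radial derivative $\omega_R(\theta)$ of $u_R$ at $e^{i\theta}$, taken from inside, is continuous and less than $1/2$ on $[0,\theta_R)$. If $R\le1/2$, it tends to $1/2$ as $\theta\to\theta_R$.
\item The function $\Delta(R)=\omega_R(0)$ is a convex decreasing bijection $(0,1)\to(0,1/2)$. It satisfies $\Delta(R)\le p_R$ and
\begin{equation}\label{eq:tangent}
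\Delta(R)\ge\frac12-\frac1\pi+\frac{2\log2}\pi\Big(\frac12-R\Big),
\end{equation}
with equality at $R=1/2$.
\end{enumerate}
\end{lemma}

For $0\le\theta<\theta_R$, the measure $\mu$ of $u_R$ has the positive density $(1-2\omega_R(\theta))/(\pi\cos\theta)$ at $\sin\theta$. Define
\[
I_R(\omega)=\inf_{t>0}\,\big(u_R(t)-\omega\log t\big),\qquad0\le\omega\le1 .
\]
This function is continuous, is symmetric about $1/2$, and vanishes on $[\Delta(R),1-\Delta(R)]$. Parts 3 and 1 of the lemma give
\begin{equation}\label{eq:I}
I_R(\Delta(R)-x)=o(x)\ \text{ as }x\downarrow0,\qquad e^{nI_R(w/n)}\ge\binom nwp_R^w(1-p_R)^{n-w}.
\end{equation}

\subsection{From potentials to polynomials}\label{sec:poly}

We first move the mass of a potential $v$ away from the real $z$-axis. Let $v_\ve$ be the potential whose function $V_\ve$ agrees with $V$ on $\{s\in\R:\ve\le|s|\le1/\ve\}$ and is harmonic elsewhere. This operation commutes with duality. By the maximum principle and Dini's theorem, $v_\ve$ decreases uniformly to $v$ as $\ve\downarrow0$. Since $V_\ve$ is even and concave on $(-\ve,\ve)$, the function $v_\ve(e^{i\theta})$ is nonincreasing on $[0,\arcsin\ve]$. On the rest of $[0,\pi/2]$ it equals $v(e^{i\theta})$.

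Below, $\cN$ and $\cN^*$ are compact sets, possibly empty, that miss the real axis and are invariant under $z\mapsto-z,\bar z,1/z$.

\begin{lemma}\label{lem:approx}
Suppose that for all small $\ve$ we have $v_\ve(z)\le v_\ve(|z|)$ off $\cN$, and $v_\ve^*(z)\le v_\ve^*(|z|)$ off $\cN^*$. Then for every $\ve'>0$ there are $a>0$ and an even palindromic polynomial $P$, of some degree $k$ and positive on $\R$, such that:
\begin{enumerate}
\item $\frac1k\log|P|\le v+\ve'$ on $\C$, and $\frac1k\log P\ge v-\ve'$ on $\R$.
\item For $t\le1$, we have $|P(te^{i\theta})|\le P(t)e^{-at^2\sin^2\theta}$ off $\cN$. The same holds for $P^*$ off $\cN^*$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:saddle}
Let $T,Q$ be real polynomials that are positive on $[0,1]$. For $0<t\le1$ let $\Theta_t\subset[-\pi,\pi]$ be symmetric, contain a fixed neighborhood of $0$, and equal $[-\pi,\pi]$ for small $t$. Suppose that $|T(te^{i\theta})|\le T(t)e^{-at\theta^2}$ on $\Theta_t$, for some $a>0$. Then for all large $m$, whenever $w=mtT'(t)/T(t)$ is an integer,
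\[
\frac1{2\pi}\int_{\Theta_t}Q(z)T(z)^{m-1}z^{-w}\,d\theta\ \ge\ \frac1m\,T(t)^mt^{-w},\qquad z=te^{i\theta}.
\]
\end{lemma}

We call $t$ the \emph{saddle radius} of $w$, and the integral the \emph{main part} of the $w$-th coefficient of $QT^{m-1}$. The hypothesis and Laplace's equation show that $\log T$ is convex in $\log t$. So the saddle radius minimizes $T(t)^mt^{-w}$.

Given $P$ from Lemma \ref{lem:approx}, take $\rho<1$ close to $1$ and $\delta'>\rho P'(\rho)/(kP(\rho))$. Put $P_\rho(z)=P(\rho z)$ and
\begin{equation}\label{eq:H}
G=P^m,\qquad G_\rho=P_\rho^m,\qquad H=\delta'mk\,G_\rho-zG_\rho' .
\end{equation}
Lemma \ref{lem:saddle} applies to $G$ in the variable $z^2$, with the points of $\cN$ left out.

It also applies to $G_\rho^*$ and $H^*$, with $T=P_\rho^*$. Indeed, $H^*=mQ^*T^{m-1}$, where $Q=\delta'kP_\rho-zP_\rho'$ is positive on $[-1,1]$ by convexity and evenness. So $Q^*>0$ on $[0,1]$. With $\sigma=\frac{1-\rho}{1+\rho}$ and $\Pi(x_0,x_1)=x_0^kP^*(x_1/x_0)$, we have
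\[
T(z)=(1+\sigma)^{-k}\,\Pi(1+\sigma z,\sigma+z).
\]
Suppose that $|z|\le1$ and $\frac{\sigma+z}{1+\sigma z}\notin\cN^*$. Replacing both arguments of $\Pi$ by their moduli does not decrease $|\Pi|$. For $0\le x_1\le x_0$, convexity and palindromy show that $\Pi$ is nondecreasing in $x_1$ and that $\partial\log\Pi/\partial\log x_0\ge k/2$. Since $(1+\sigma t)^2-|1+\sigma z|^2=2\sigma t(1-\cos\theta)$, the hypothesis of Lemma \ref{lem:saddle} follows.

The polynomials $G$, $G_\rho^*$ and $H^*$ are palindromic, so radii $t\le1$ account for all their coefficients. Their constant coefficients are positive, and we count these as main parts.

\subsection{The two sides of Delsarte's LP}

For $\psi:\F\to\C$ define
\[
\|\psi\|_R=\max\big\{|\hat\psi(0)|,\ |\hat\psi(1)|,\ 2^{-R}(|\hat\psi(0)|+|\hat\psi(1)|)\big\}.
\]
For $a,b\ge0$ this gives $\|(a,b)\|_R=\max\{\frac{a+b}2,\,2^{-R}a,\,2^{-R}b\}$.

\begin{proposition}\label{prop:upper}
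Let $f\in K$.
\begin{enumerate}
\item If $\delta=\Delta(R)$ and $M=2^{Rn}$, then for all $w$,
\[
2^ne^{nI_R(w/n)}\,\overline f(w)/M\le e^{o(n)}f(0),\qquad 2^ne^{nI_{1-R}(w/n)}\,\overline{\hat f}(w)\le e^{o(n)}f(0).
\]
\item Fix $R_1,R_2\in(0,1)$. Split $[n]$ into two blocks of sizes $n_1,n_2\ge n/3$ with $n_1\Delta(R_1)+n_2\Delta(R_2)\le\delta n$, and let $R(i)=R_j$ on block $j$. Then for all $\psi_1,\dots,\psi_n:\F\to\C$,
\begin{align*}
\Big|\sum_xf(x)\prod_i\psi_i(x_i)\Big|&\le e^{o(n)}f(0)\prod_i2^{R(i)}\|\psi_i\|_{R(i)},\\
\Big|\sum_x\hat f(x)\prod_i\psi_i(x_i)\Big|&\le e^{o(n)}f(0)\prod_i\|\psi_i\|_{1-R(i)}.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\ve>0$. By Lemmas \ref{lem:angle} and \ref{lem:u}, Lemma \ref{lem:approx} applies to $u_R$ with $\cN=\cN^*=\emptyset$. Take $\rho$ close to $1$, and then $\ve'$ small. By strict convexity we may take $\delta'<\Delta(R)$.

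Write $n=mk+l$ with $1\le l\le k$, and let $g$ have the enumerator $(1+z)^lG_\rho$. By Section \ref{sec:poly}, we have $g\ge0$ and $\hat g\ge0$, and $(D-|x|)g(x)$ has a nonnegative Fourier transform, where $D=\delta'n+k$. Hence $\sum_x f(x)g(x)(D-|x|)\ge0$. When $D\le d-1$ this gives
\begin{equation}\label{eq:fg}
\sum_xf(x)g(x)\le d\,g(0)f(0).
\end{equation}
Here $g(0)\le e^{\ve n}2^{(R-1)n}$. By Lemma \ref{lem:saddle}, the $w$-th coefficient of the enumerator of $g$ is at least $e^{n(I_R(w/n)-\ve)}$. For $w\le mk$, the $w$-th coefficient of its dual is at least $2^{Rn}e^{n(I_{1-R}(w/n)-\ve)}$. Part 1 follows from \eqref{eq:fg} and \eqref{eq:mac}; for $w>mk$ use $\hat f\le\hat f(0)$.

For part 2, take the tensor product of two such functions $g$, one on each block. The two values of $D$ add up to at most $d-1$, so \eqref{eq:fg} still holds. With \eqref{eq:I} it gives
\[
\sum_xf(x)\prod_i\phi_i(x_i)\le e^{o(n)}f(0),\qquad\phi_i=(1,\,2^{1-R(i)}-1).
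\]
Let $a_i\ge b_i$ be the two values of $|\hat\psi_i|$. Take absolute values first on the Fourier side and then on the original side. This replaces $\psi_i$ by $(a_i+b_i,a_i-b_i)$, which is nonnegative and has a nonnegative transform. The function $2^{R(i)}\|\psi_i\|_{R(i)}\phi_i$ dominates it on the Fourier side if $b_i\le(2^{R(i)}-1)a_i$, and pointwise otherwise. Replacing the factors one at a time proves the first inequality. The second follows from $|\sum\hat f\prod\psi_i|\le\sum f\prod|\hat\psi_i|$ and $2^R\big\||\hat\psi|\big\|_R=\|\psi\|_{1-R}$.
\end{proof}

\begin{proposition}\label{prop:h}
Let $\delta<\Delta(R)$ and $\Lambda=e^{cn}$. For large $n$ there is a real function $h$ of the weight such that
\[
h(x)=-1\ \text{ if }|x|<d,\qquad|h(x)|\le\tfrac12\ \text{ if }|x|\ge d,\qquad2^n|\hat h|\le\Lambda .
\]
If $c$ is small enough, we may also require $|h(x)|\le\Lambda \sigma^{|x|}$, where $\sigma^2=Cc/\log(1/c)$ and $C$ is an absolute constant.
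\end{proposition}

\begin{proof}
For a real polynomial $G$ of degree at most $n$, put
\[
N_1=\sum_w|G_w|,\qquad N_2=\Lambda\sup_{y\in\R}|G(iy)|(1+y^2)^{-n/2}.
\]
By the definition of $u_R$, we have $|G|\le(N_1+N_2)e^{nu_R}$. Choose $t<1$ with $u_R(t)<\delta\log t$. Cauchy's estimate on $|z|=t$ gives $\sum_{w<d}|G_w|\le\frac13(N_1+N_2)$ for large $n$. So
\[
\Big|\sum_{w<d}G_w\Big|\le\frac12\sum_{w\ge d}|G_w|+N_2 .
\]
By the Hahn--Banach theorem there are numbers $h_w$, equal to $-1$ for $w<d$ and of modulus at most $1/2$ otherwise, such that $|\sum_wh_wG_w|\le N_2$ for all $G$. Put $h(x)=h_{|x|}$. The choice $G=(1+z)^{n-|\xi|}(1-z)^{|\xi|}$ gives the bound on $\hat h(\xi)$.

Now let $c$ be small. By Lemma \ref{lem:u} and duality, $u_R$ vanishes on the unit circle, and in the disc it meets the second constraint of \eqref{eq:obstacle} exactly on a segment $[-iy_0,iy_0]$. It is harmonic off this segment. By the maximum principle, the argument above works with $N_2$ restricted to $|y|\le y_0$. The choice $G=z^w$ then gives $|h_w|\le\Lambda y_0^w$.

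It remains to bound $y_0$. Since $u_R\le0$ in the disc, $y_0^2\le e^{2c}-1$. Let $\nu$ be the Riesz measure of $u_R$ on the segment, so that $u_R(iy)=\int\log\frac{|y-y'|}{1-yy'}\,d\nu(y')$. At $y=0$ this gives $c\ge\|\nu\|\log(1/y_0)$. For $0\le y\le y_0/2$ it gives
\[
\frac{y_0^2}4\le u_R(iy_0)-u_R(iy)\le\int\log\frac{4y_0}{|y-y'|}\,d\nu(y').
\]
Averaging over $y$, we get $y_0^2=O(\|\nu\|)=O(c/\log(1/c))$.
\end{proof}

The function $\mathbf 1_{\{0\}}+(1+h)/\Lambda$ is feasible for Delsarte's LP and has value $\Omega(2^{Rn})$. Together with Proposition \ref{prop:upper}(1) at $w=0$, this recovers Salmon's theorem in the form
\[
L_1=2^{Rn+o(n)}\quad\text{when }\delta=\Delta(R).
\]

\section{On Oscillating Solutions}\label{sec:gap}

In this section $\delta=\Delta(R)$, $M=2^{Rn}$, $R_0=\min(R,1-R)$ and $\vartheta=\theta_{R_0}$. We work on the side whose rate is $R_0$. For an admissible function $F$ of $j$ rows, put
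\[
F^\circ=F/M^j\ \text{ if }R<\tfrac12\ \text{(the \emph{primal case})},\qquad F^\circ=\hat F\ \text{ if }R\ge\tfrac12\ \text{(the \emph{dual case})}.
\]
Then $F^\circ$ is nonnegative and $\GL(j,2)$-invariant. With all rows but the last fixed, $F^\circ(X,\cdot)$ equals $f_X^\circ$ for some $f_X\in K$, and $f_X(0)=F(\cdot,0)^\circ(X)$. Proposition \ref{prop:upper}(2) with $R_1=R_2=R$ gives, for $f\in K$,
\begin{equation}\label{eq:prod}
\Big|\sum_xf^\circ(x)\prod_i\psi_i(x_i)\Big|\le e^{o(n)}f(0)\prod_i\|\psi_i\|_{R_0}.
\end{equation}

Let $\psi_{p,\theta}=(2(1-p),\,2pe^{i\theta})$. An \emph{$\ve$-window} is a compact set of such functions with $|p-\frac12|\le\ve$ and $\theta\in\pm(\vartheta-\ve,\vartheta)+\pi\Z$.

\subsection{Nearly optimal solutions oscillate}

The next proposition shows that a solution of value close to $M$ correlates with $\psi^{\otimes n}$ for some $\psi$ in a window.

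\begin{proposition}\label{prop:osc}
For every small $\ve>0$ there are an $\ve$-window $Z$ and a constant $C$ with the following property. Let $\eta>0$ be small, and let $n$ be a large multiple of a suitable $k=k(\eta)$. Then there are positive functionals $\alpha,\beta$ and a complex measure $\nu$ on $Z$, with $\|\nu\|\le e^{C\eta n}$, such that for $f\in K$:
\begin{enumerate}
\item $\alpha(f)-\beta(f)=\ell(f)$, where $\ell(f)=\int\sum_xf^\circ(x)\psi^{\otimes n}(x)\,d\nu(\psi)$.
\item The functional $\alpha(f)-e^{-0.01\eta n}M^{-1}\sum f$ is positive.
\item $\beta(f)\le e^{-0.99\eta n}f(0)$.
\item If $R\le3/4$, then $\alpha(f)\le e^{0.9\eta n}f(0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: perturbing the potential.} Choose
\[
\max(p_{R_0},\tfrac12-\ve)<\omega_0<\omega_1<\omega_2<\tfrac12 .
\]
By Lemma \ref{lem:u}(4) there is a closed interval $J\subset(\vartheta-\ve,\vartheta)$ on which $\omega_{R_0}>\omega_2$. Let $[a,a']$ be its image under $\sin$ in the primal case, and under $1/\sin$ in the dual case. We take $J$ so short that $a'\le1.01a$. If $R\le3/4$, Lemma \ref{lem:u}(2) lets us also assume $a\le2.5$. Put $\Theta=\pm J+\pi\Z$. Let $Z$ be the window given by $|p-\frac12|\le\ve$ and an interval slightly larger than $J$.

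Put $a_0=0.98\min(a,1)$, and define a smooth even function $b$ on $\R$ as follows. It vanishes on $[0,a_0]$, and decreases to $-1$ on $[a_0,0.99\min(a,1)]$. From there on it equals $-1$ plus a nonnegative bump, which is supported inside $(a,a')$ and has integral $1.05a^2/a_0$. Extend $b$ harmonically to both half-planes. We have
\[
\int_0^\infty\frac{b(s)}{s^2}\,ds>0,\qquad b(iy)=\frac2\pi\int_0^\infty\frac{|y|\,b(s)}{s^2+y^2}\,ds\le\frac{1.05a}{\pi a_0}.
\]
The last bound is less than $0.86$ if $a\le2.5$.

Let $v(z)=u_R(z)+\eta\,b(s(z))$. The Riesz measure of $b$ has a bounded density on $\R$, which is nonnegative wherever $b$ takes its minimum $-1$. On the closure of $\{s\in\R:b(s)>-1\}$, the measure of $u_R$ has density bounded below, by Lemma \ref{lem:u}(4) for $R$ and for $R_0$. So $v$ is a potential for small $\eta$. It satisfies
\[
v(0)=-c-\eta,\qquad v(1)=0,\qquad v'(1^-)=\delta-\Omega(\eta).
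\]
If $R\le3/4$, then also $v\le u_R+0.86\eta$ on $\R$.

\emph{Step 2: the exceptional set.} Let $v^\circ=v$ in the primal case and $v^\circ=v^*-R\log2$ in the dual case. Write $v^\circ=u_{R_0}+\eta b^\circ$. The bump now lies on the arcs $\theta\in\Theta$ of the unit circle. The other one of $v,v^*$ is nonincreasing on the quarter circle, so by Lemma \ref{lem:angle} it needs no exceptional set in Lemma \ref{lem:approx}.

Let $b_1$ be the harmonic extension of the bump to the whole disc. For small $\ve_1$, Lemma \ref{lem:angle} applies to $v_1=(v^\circ)_{\ve_1}-\eta b_1$. So $-\partial_\theta v_1$ is a nonnegative harmonic function on the open quarter disc. At a fixed interior point it is within $O(\eta)$ of $-\partial_\theta u_{R_0}$. The latter is positive, since otherwise $u_{R_0}$ would be radial, hence constant in the disc. Harnack's inequality and comparison with the Green function now give $-\partial_\theta v_1=\Omega(t^2(1-t)\sin2\theta)$. Thus
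\[
v_1(t)-v_1(te^{i\theta})=\Omega\big(t^2(1-t)\sin^2\theta\big),
\]
uniformly in $\eta$ and $\ve_1$.

On the other hand, $b_1$ is a smooth function of $z^2$ on the closed disc, is even in $\theta$, and vanishes on the circle outside the bump. So $b_1(te^{i\theta})-b_1(t)$ is $O(t^2(1-t)\sin^2\theta)$ for $\theta$ outside the support of the bump, and is $O(t^2)$ always. It follows that $(v^\circ)_{\ve_1}(te^{i\theta})\le(v^\circ)_{\ve_1}(t)$, unless $\theta$ is in that support and $|\log t|=O(\eta)$.

Take $\rho=1-\eta^2$, and apply Lemma \ref{lem:approx} to $v$ with $\ve'\le\eta^2$ small. Since $\rho v'(\rho)<\delta$, we may take $\delta'=\delta$ in \eqref{eq:H}, with $n=mk$. Put $U=G$ in the primal case and $U=H^*/M$ in the dual case. The M\"obius map of Section \ref{sec:poly} moves points of the disc by $O(\eta^2)$. So for a large constant $A$, Lemma \ref{lem:saddle} applies to $U$ with the set
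\[
\cN=\{te^{i\theta}:|\log t|\le A\eta,\ \theta\in\Theta\}
\]
left out. It applies to the other one of $G,H^*$ with nothing left out. We also require $A(\omega_2-\omega_1)\ge1+\max b$.

\emph{Step 3: the coefficients of $U$.} Call a quantity indexed by $w$ \emph{negligible} if its modulus is at most $e^{n(I_{R_0}(w/n)-0.995\eta)}$. Put
\[
o_w=\frac1{2\pi}\int_{\Theta\cap[-\pi,\pi]}U(e^{i\theta})e^{-iw\theta}\,d\theta,\qquad
q_w=(n+1)\binom nw\int_{\omega_0}^{1-\omega_0}p^w(1-p)^{n-w}\,dp .
\]
We claim that
\begin{equation}\label{eq:decomp}
U_w=(\text{main part})+q_wo_w+(\text{negligible}).
\end{equation}
By symmetry, assume $\omega=w/n\le1/2$. In the primal case all terms vanish for odd $w$. On $\cN$, for $t\le1$,
\[
\tfrac1n\log|U(z)z^{-w}|\le(\omega_2-\omega)\log t+\eta b^\circ(z)+O(\eta^2),
\]
and $b^\circ=-1+O(\eta)$ on the radial sides of $\cN$.

Suppose $\omega\le\omega_1$. An arc that crosses $\cN$ at a radius $t\le1$ can be pushed in to the radius $e^{-A\eta}$, at the cost of two radial segments. On the new contour the integrand is at most $e^{-n(\eta-O(\eta^2))}$. So this bounds the integral over the arc. In particular it bounds $|o_w|$.

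Let $t$ be the saddle radius of $w$. If $t<e^{-A\eta}$, then $U_w$ equals its main part. To treat the other case, let $T=P$ or $T=P_\rho^*$ be the polynomial underlying $U$. For $-2A\eta\le\log t'\le0$,
\[
\tfrac1k\log T(t')=\text{const}+\Delta(R_0)\log t'+O(\eta^2).
\]
This function is convex in $\log t'$, with slope $\omega$ at $t$. Hence $t\ge e^{-A\eta}$ forces $\omega\ge\Delta(R_0)-O(\eta)$, and then $I_{R_0}(\omega)=o(\eta)$ by \eqref{eq:I}. So for $\omega\le\omega_1$ the arcs in $\cN$ contribute a negligible amount. For $\omega>\omega_1$, convexity forces $|\log t|=O(\eta^2)$. Pushing the arcs out to the unit circle then shows that they contribute $o_w$ plus a negligible amount.

It remains to replace $\mathbf 1[\omega>\omega_1]$ by $q_w$. The number $q_w$ is the probability that a $\mathrm{Beta}(w+1,n-w+1)$ variable lies in $[\omega_0,1-\omega_0]$. For $\omega>\omega_1$ we have $1-q_w=e^{-\Omega(n)}$, with a constant independent of $\eta$, while $|o_w|\le e^{O(\eta)n}$. For $\omega\le\omega_1$ it suffices to check that $q_w\le(n+1)e^{nI_{R_0}(\omega)}$. This is trivial if $\omega\ge\Delta(R_0)$. Otherwise $\omega\le p_{R_0}\le\omega_0$, and it follows from \eqref{eq:I}. This proves \eqref{eq:decomp}.

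\emph{Step 4: the functionals.} By \eqref{eq:mac},
\[
2^n\sum_w\frac{H^*_w}M\,\overline{\hat f}(w)+2^n\sum_w(w-\delta n)\rho^wG_w\,\frac{\overline f(w)}M=0 .
\]
In the second sum only $w=0$ and $w\ge d$ contribute. Substitute \eqref{eq:decomp}, and call the sum of the terms containing $q_wo_w$ by the name $-\ell(f)$.

In the dual case $\ell$ has the required form by the definitions of $q_w$ and $o_w$. In the primal case there is the extra factor $(w-\delta n)\rho^w$. By Cauchy's formula it is an integral of $\zeta^w$ over $|\zeta-\rho|=1/n$, against a measure of mass $O(n)$. Multiplying $\psi(1)$ by $\zeta$ changes $p$, $\theta$ and the normalization by $O(\eta^2)$, so we stay in $Z$.

Apart from the term $w=0$ of the second sum, all main parts enter with positive signs. Put them in $\alpha$. The term $w=0$ of the first sum is $H(1)M^{-1}\sum f$, and $H(1)\ge e^{-O(\eta^2)n}$. This gives part 2.

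Distribute the negligible terms, and the term containing $G_0\le e^{n(I_R(0)-\eta+\eta^2)}$, between $\alpha$ and $-\beta$ according to their signs. Part 1 now holds, and part 3 follows from Proposition \ref{prop:upper}(1).

Finally, let $R\le3/4$. Since $v\le u_R+0.86\eta$ on $\R$, the main parts of $G_w$ and $H^*_w/M$ are at most $e^{n(I_R(w/n)+0.87\eta)}$ and $e^{n(I_{1-R}(w/n)+0.87\eta)}$, respectively. The same proposition gives part 4.
\end{proof}

\subsection{The second level}

Let $0.091\le\delta\le0.292$. By Lemma \ref{lem:u}(5), we have $\Delta(\frac34)\le\frac12\Delta(\frac12)<\delta<\Delta(\frac14)$. So $\frac14<R<\frac34$.

\begin{lemma}\label{lem:two}
If $\ve$ is small enough, then for every $\ve$-window $Z$ there is $\kappa>0$ such that, for large $n$, all $F$ feasible at level $2$, and all $\psi,\psi'\in Z$,
\[
\Big|\sum_{x,y}F^\circ(x,y)\,\psi^{\otimes n}(x)\,\psi'^{\otimes n}(y)\Big|\le e^{-\kappa n}.
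\]
\end{lemma}

\begin{proof}
Put $\phi_j(y)=\psi(y+j)\psi'(y)$ for $j\in\F$, and $f=F(\cdot,0)$. By $\GL(2,2)$-invariance the sum equals
\[
\sum_x\sum_yf_x^\circ(y)\prod_i\phi_{x_i}(y_i),\qquad\text{where }f_x\in K\text{ and } f_x(0)=f^\circ(x).
\]

First let $R=1/2$, so that $\vartheta=\pi/2$. Each $\phi_j$ is close to a unimodular multiple of a character. So $a_j=\|\phi_j\|_{R_0}$ equals $\max|\hat\phi_j|$, is close to $1$, and is at most the mean of $|\phi_j|$. Applying \eqref{eq:prod} twice bounds the sum by $e^{o(n)}(\frac{a_0+a_1}2)^n$. Since $|\psi|$ and $|\psi'|$ have mean $1$, we have $\frac{a_0+a_1}2\le1$. Equality would need both $\theta+\theta'$ and $\theta-\theta'$ to lie in $\pi\Z$, which does not happen on $Z$. Compactness finishes this case.

Now let $R\ne1/2$, so that $0<\vartheta<\pi/2$. We first take $p=p'=1/2$ and $\theta,\theta'\in\pm\vartheta+\pi\Z$. Then one of $\phi_0,\phi_1$ is a unimodular multiple of a character. The other one, $\phi$, has Fourier coefficients of moduli $\cos\vartheta$ and $\sin\vartheta$. We claim that there are $R_1,R_2\in(0,1)$ with $\Delta(R_1)+\Delta(R_2)<2\delta$ and
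\begin{equation}\label{eq:split}
\|\phi\|_{1-R_1}<1\ \text{ (dual case)},\qquad2^{R_1+R_2-2R}\|\phi\|_{R_1}<1\ \text{ (primal case)}.
\end{equation}
In the dual case take $R_1$ slightly below $1/2$ and $R_2$ close to $1$. This works because $\Delta(\frac12)<2\delta$ and $\cos\vartheta+\sin\vartheta\le\sqrt2$. The primal case is checked in Appendix \ref{app:num}.

Fix a small $\ve_1>0$. If $\big||x|-n/2\big|\le\ve_1n$, apply Proposition \ref{prop:upper}(2) to $f_x$. The blocks are the support of $x$ and its complement, with $R_1$ on the block that carries $\phi$. By \eqref{eq:split}, the inner sum is at most $e^{-\Omega(n)}f^\circ(x)$ in modulus. For all other $x$ it is at most $e^{o(n)}f^\circ(x)(\max_{j,y}|\phi_j(y)|)^n$.

By \eqref{eq:prod}, the total mass of $f^\circ$ is at most $e^{o(n)}$. The same bound with $\psi_i=(1\pm\ve_1,1\mp\ve_1)$ shows that the mass on $\big||x|-n/2\big|>\ve_1n$ is $e^{-\Omega(n)}$. So the whole sum is $e^{-\Omega(n)}$. All the exponents in this argument are continuous in $\psi$ and $\psi'$, so the conclusion persists on $\ve$-windows for small $\ve$.
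\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}(1)]
Take $\ve$ as in Lemma \ref{lem:two}, then $Z$ and $C$ from Proposition \ref{prop:osc}, and then $\eta$ small with $(2C+1)\eta<\kappa$. Let $F$ be feasible at level $2$. Since $\alpha-\beta=\ell$ on the span of $K$, and $F$ is symmetric,
\[
(\alpha\otimes\alpha)(F)=(\ell\otimes\ell)(F)+2(\alpha\otimes\beta)(F)-(\beta\otimes\beta)(F).
\]
By $(C2)$, a tensor product of positive functionals is nonnegative on $F$. So $(\beta\otimes\beta)(F)\ge0$, and the left side is at least $e^{-0.02\eta n}M^{-2}\sum F$. Applying $\alpha$ in the first row gives an element of $K$, so
\[
(\alpha\otimes\beta)(F)\le e^{-0.99\eta n}\alpha(F(\cdot,0))\le e^{-0.09\eta n}.
\]
By Lemma \ref{lem:two}, $|(\ell\otimes\ell)(F)|\le e^{-\eta n}$. Hence $L_2'\le3e^{-0.07\eta n}M^2$. The case $r>2$ follows from \eqref{eq:submult}.
\end{proof}

\subsection{Linear levels}\label{sec:lin}

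Now $\delta\in(0,1/2)$ is arbitrary. The LP has no semidefinite constraints. At a linear level, however, we can average over exponentially many combinations of rows, and this gives a Cauchy--Schwarz inequality with an exponentially small error.

Fix $l$ with $1+2^{-R_0l}<2^{R_0}$. Let $F\ne0$ be admissible at a level $r\ge\lambda n/2$, and let $X$ be a random matrix with law proportional to $F^\circ$. The law of its first $j$ rows is $F_j^\circ$ for an admissible function $F_j$. Put $B=\max_{0\le j\le l+1}F_j(0)\ge1$. In the dual case $F_j(0)=1$. In the primal case $F_j(0)=M^jm_{r-j}/m_r$, in the notation of Section \ref{sec:cond}.

\begin{lemma}\label{lem:weyl}
If $\ve$ is small enough in terms of $\delta$ and $\lambda$, then for every $\ve$-window $Z$ there is $\kappa>0$ such that $|\sum_x F_1^\circ(x)\psi^{\otimes n}(x)|\le Be^{-\kappa n}$ for all $\psi\in Z$ and large $n$.
\end{lemma}

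\begin{proof}
For $\Psi:\F^j\to\C$, let $[\Psi]$ be the expected product of $\Psi$ over the columns of the first $j$ rows of $X$. For $\Psi\ge0$, define $\|\Psi\|$ by applying $\|\cdot\|_{R_0}$ in one variable after another. Repeated use of \eqref{eq:prod} gives $[\Psi]\le e^{o(n)}B\|\Psi\|^n$ for $j\le l+1$. If $\Psi$ is close to the constant $1$, then $\|\Psi\|$ is its mean.

Put $\Psi_0=\psi$. For $a\in\F^j$ and $a',x\in\F$, define
\[
A_j(a)=\E_x|\Psi_j(a,x)|,\qquad\Psi_{j+1}(a,a',x)=\frac{\Psi_j(a,x)\overline{\Psi_j(a,x+a')}}{A_j(a)} .
\]
For $j\le l$, the functions $|\Psi_j|$ and $A_j$ have mean $1$ and values $1+O(\ve)$.

Let $Y$ consist of the first $j$ rows of $X$, and let $y$ range over the $2^{r-j}-1$ nontrivial combinations of the other rows. By invariance, $(Y,y)$ is distributed as $j+1$ rows of $X$. For two different combinations, $(Y,y+y',y)$ is distributed as $j+2$ rows. Average over $y$ inside the expectation defining $[\Psi_j]$, and apply Cauchy--Schwarz with the weight $A_j^{\otimes n}(Y)$. This gives, for $j<l$,
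\[
\big|[\Psi_j]\big|^2\le[A_j]\Big(\big|[\Psi_{j+1}]\big|+\frac{e^{O(\ve)n}}{2^{r-j}-1}\Big)\le e^{o(n)}B\Big(\big|[\Psi_{j+1}]\big|+e^{-\Omega(n)}\Big).
\]
So it suffices to prove $|[\Psi_l]|\le Be^{-\Omega(n)}$.

Let $\hat\Psi_l(a,\xi)$ be the transform in the last variable, and put $b_\xi=\big\||\hat\Psi_l(\cdot,\xi)|\big\|$. Apply Parseval's identity in the last row and take absolute values. Eliminate the first $l$ rows by \eqref{eq:prod}. With $f=F_{l+1}(0,\dots,0,\cdot)\in K$, we obtain
\[
\big|[\Psi_l]\big|\le e^{o(n)}\sum_\xi2^n\widehat{f^\circ}(\xi)\,b_0^{n-|\xi|}b_1^{|\xi|}\le e^{o(n)}B\max\big\{b_0,\ b_1,\ 2^{-R_0}(b_0+b_1)\big\}^n .
\]
The last step is Proposition \ref{prop:upper}(2) with $R_1=R_2=R$.

The function $\Psi_l(a,x)$ is positive unless $a=(1,\dots,1)$, where its argument is $-2^{l-1}\theta(-1)^x$. At $p=1/2$ we therefore have $b_0\le1$ and $b_1\le2^{-R_0l}$. By the choice of $l$, the last two entries of the maximum are less than $1$ for small $\ve$.

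It remains to check that $b_0<1$ on $Z$. If $|\cos(2^{l-1}\vartheta)|<1$, this holds at $(p,\theta)=(\frac12,\vartheta)$, and hence on $Z$ by continuity. Otherwise $|\hat\Psi_l(\cdot,0)|$ is close to $1$ and is at most $A_l$, so $b_0$ is its mean and $b_0\le1$. The inequality is strict, because $|\cos(2^{l-1}\theta)|<1$ on $Z$. Compactness finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:linear} and \ref{thm:obj}(2)]
Apply parts 1--3 of Proposition \ref{prop:osc} to $F_1$, with $(C+1)\eta<\kappa$. By Lemma \ref{lem:weyl},
\[
M^{-1}\sum F_1\le2Be^{-0.98\eta n}.
\]
The dual case is the case $\delta\le\frac12-\frac1\pi$. There $B=1$, and $F_1=F(\cdot,0,\dots,0)$ for feasible $F$. So $L_r\le2Me^{-0.98\eta n}$ for all $r\ge\lambda n/2$. This proves Theorem \ref{thm:obj}(2), and Theorem \ref{thm:linear} follows in this case from \eqref{eq:submult}.

In the primal case $\sum F_1=M$, so $B\ge\frac12e^{0.98\eta n}$. Since $m_{j+1}\le e^{o(n)}Mm_j$ for all $j$, we get $m_r\le e^{-0.9\eta n}M^{l+1}m_{r-l-1}$. That is,
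\[
L'_r\le e^{-0.9\eta n}M^{l+1}L'_{r-l-1}\qquad\text{for all }r\ge\lambda n/2 .
\]
For $r\ge\lambda n$, iterate this down to a level $j\le r/2$, and use $L_j'\le L_1^j$.
\end{proof}

\section{On Small Distances}\label{sec:small}

We prove Theorem \ref{thm:fixed}(2). Fix $r$, let $\delta$ be small, and take any $R$ slightly below $\cR_1(\delta)$. By \eqref{eq:submult}, it suffices to construct a feasible solution with $\sum F=\Omega(2^{rRn})$. Implicit constants may depend on $r$. We write $o_\delta(1)$ for a quantity that is small when $\delta$ is small and then $n$ is large.

Take $h$, $\Lambda$ and $\sigma$ from Proposition \ref{prop:h}, and put $q=\Lambda/2^n=2^{-Rn}$. Define $w_0$ by $\sigma^{-w_0}=\Lambda$. By the Gilbert--Varshamov bound we may assume $c\le1.1\,\delta\log(1/\delta)$. Then
\begin{equation}\label{eq:hdecay}
|h(x)|\le\sigma^{(|x|-w_0)^+},\qquad w_0\le3d,\qquad\sigma/\sqrt c=o_\delta(1).
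\end{equation}
Put $A=2^{r+2}$ and
\[
\cB=\{x:|x|<d\},\qquad\cE=\big\{\xi\ne0:\big|n-2|\xi|\big|>A\sqrt c\,n\big\}.
\]
Parseval's identity for $h$ gives $|\cB|\le\Lambda^2$. Hoeffding's inequality gives $\tau:=q|\cE|\le2\Lambda^{1-A^2/2}$.

Let $m\le r$. For a function $\Phi$ on $\F^{m\times n}$, a subspace $W\le\F^m$, and $X,\Xi\in\F^{m\times n}$, put
\[
\Phi_W(X,\Xi)=\E_Y\,\Phi(X+Y)\chi_\Xi(Y),
\]
where $Y$ is uniform among the matrices with all columns in $W$. Define
\[
\rk_W\Xi=\dim\{a\tr\Xi:a\in W\},\qquad\|\Phi\|=\max_{W,X,\Xi}\,q^{-\rk_W\Xi}\,|\Phi_W(X,\Xi)| .
\]
The choice $W=0$ shows that $\|\Phi\|\ge\max|\Phi|$. Call $\Xi$ \emph{balanced on $W$} if $a\tr\Xi\notin\cE$ for all $a\in W$.

\subsection{A first approximation}

The product
\[
G(X)=\prod_{0\ne v\in\F^m}\big(1+h(v\tr X)\big)
\]
vanishes if some $v\tr X$ with $v\ne0$ lies in $\cB$. Otherwise it is at least $2^{1-2^r}$.

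\begin{lemma}\label{lem:kirk}
We have $\|G\|=O(\Lambda^{2^r})$. If $\Xi$ is balanced on $W$, then $|G_W(X,\Xi)|=O(q^{\rk_W\Xi})$.
\end{lemma}

\begin{proof}
The factors with $v\in W^\perp$ do not depend on $Y$. We may assume that none of them vanishes, so $|v\tr X|\ge d$ for all $0\ne v\in W^\perp$. Expand the other factors into terms $\prod_{v\in\cS}h(x_v)$, where $x_v=v\tr(X+Y)$.

Choose $v_1,\dots,v_j\in\cS$ forming a basis of the span of $\cS$ modulo $W^\perp$. The vectors $y_i=x_{v_i}$ are independent and uniform. Every other $v\in\cS$ has
\[
x_v=z_v+\sum_{i\in T_v}y_i,
\]
where $T_v\ne\emptyset$, the vector $z_v$ is fixed, and $|z_v|\ge d$ if $|T_v|=1$. The contribution of the term is either zero or $\pm2^{-jn}\Sigma$, where
\[
\Sigma=\sum_{y_1,\dots,y_j}\ \prod_{v\in\cS}h(x_v)\prod_{i=1}^j\chi_{\xi_i}(y_i)
\]
and $\xi_1,\dots,\xi_j$ span $\{a\tr\Xi:a\in W\}$.

Expand the factors outside the basis into characters. Since $\sum|\hat h|\le\Lambda$, we get $|\Sigma|\le\Lambda^{2^r}$. This proves the first claim. It also suffices for the second when the $\xi_i$ are dependent, because $\Lambda^{2^r}\le2^n$.

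So let the $\xi_i$ be independent, with no combination in $\cE$. We show that $|\Sigma|\le\Lambda^j$. A variable $y_i$ that occurs in only one factor splits off and contributes at most $\Lambda$. We may therefore assume that $j\ge1$ and that every $y_i$ occurs in at least two factors.

We first discard the heavy terms. In each coordinate, the bits of $(x_v)_{v\in\cS}$ range over a coset of a linear code of distance at least $2$. The sum of $(\sqrt c)^{\text{weight}}$ over this coset is at most $1+2^rc$ if it contains $0$, and at most $2^r\sqrt c\le1$ otherwise. Hence
\[
\sum_y(\sqrt c)^{\sum_v|x_v|}\le\Lambda^{2^r}.
\]
Put $D=2^{r+1}cn/\log(\sqrt c/\sigma)=o_\delta(1)\,cn$. Since $|h(x)|\le\Lambda\sigma^{|x|}$, the terms of $\Sigma$ with $\sum_v|x_v|>D$ contribute at most $\Lambda^{2^{r+1}}(\sigma/\sqrt c)^D=1$.

If any term remains, the union $I$ of the supports of the $z_v$ has size at most $D$. Group the remaining terms by the entries of $(y_1,\dots,y_j)$ on $I$, and by the numbers $k_a$ of columns outside $I$ equal to each nonzero $a\in\F^j$. There are $\Lambda^{o_\delta(1)}$ groups, and the weights $|x_v|$ are constant on each.

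Put $\xi_a=\sum_i a_i\xi_i$ and $N=\sum_a k_a$. Up to sign, the sum of the characters over a group is the coefficient of $\prod_a\zeta_a^{k_a}$ in
\[
\prod_{l\notin I}\Big(1+\sum_{a\ne0}\zeta_a(-1)^{(\xi_a)_l}\Big).
\]
Apply Cauchy's estimate on $|\zeta_a|=\sigma$, using $|1+\zeta|\le\exp(\operatorname{Re}\zeta+|\zeta|^2/2)$ and $0\ne\xi_a\notin\cE$. The coefficient has modulus at most
\[
\sigma^{-N}\exp\big(2^r\sigma(A\sqrt c\,n+D)+4^r\sigma^2n\big)=\sigma^{-N}\Lambda^{o_\delta(1)} .
\]

Pick $v\in\cS$ outside the basis, and put $T=T_v$. The vectors $x_v$ and $y_i$, $i\in T$, add up to $z_v$. So they cover each coordinate of $z_v$ at least once, and each coordinate outside $I$ an even number of times. Therefore
\[
N\le\frac12\Big(|x_v|+\sum_{i\in T}|y_i|-|z_v|\Big)+\sum_{i\notin T}|y_i| .
\]
Use $(w-w_0)^+\ge\frac12(w-w_0)$ for these $|T|+1$ vectors, and $(w-w_0)^+\ge w-w_0$ for the other $y_i$. We get
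\[
N-\sum_{v'\in\cS}(|x_{v'}|-w_0)^+\le jw_0-\frac{(|T|-1)w_0+|z_v|}2\le\Big(j-\frac16\Big)w_0 .
\]
By \eqref{eq:hdecay}, $|\Sigma|\le1+\Lambda^{j-1/6+o_\delta(1)}\le\Lambda^j$.
\end{proof}

\subsection{Removing the unbalanced frequencies}

\begin{lemma}\label{lem:Gm}
For each $m\le r$ there is a $\GL(m,2)$-invariant function $G^{(m)}$ on $\F^{m\times n}$ with $\|G^{(m)}\|=O(1)$. It vanishes if some $v\tr X$ with $v\ne0$ lies in $\cB$, and is at least $2^{-2^r}$ otherwise.
\end{lemma}

\begin{proof}
For nonzero $v,a\in\F^m$, let $\sM_v$ multiply a function by $\mathbf 1_{\cB}(v\tr X)$, and let $\sN_a$ multiply its Fourier transform by $\mathbf 1_{\cE}(a\tr\Xi)$. The two operators commute when $v\perp a$. We need two estimates.

If $a\in W$, then $(\sN_a\Phi)_W=\mathbf 1_\cE(a\tr\Xi)\Phi_W$. If $a\notin W$, then
\[
(\sN_a\Phi)_W(X,\Xi)=\sum_{\zeta\in\cE}\Phi_{W+\langle a\rangle}(X,\Xi^\zeta),
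\]
where $\Xi^\zeta$ agrees with $\Xi$ on $W$ and $a\tr\Xi^\zeta=\zeta$. The rank goes up by one for all but at most $2^r$ values of $\zeta$, and for all of them if $\Xi$ is balanced on $W$. Hence $\|\sN_a\Phi\|=O(\|\Phi\|)$, and
\begin{equation}\label{eq:N}
|(\sN_a\Phi)_W(X,\Xi)|\le\tau\|\Phi\|\,q^{\rk_W\Xi}\qquad\text{if $\Xi$ is balanced on }W.
\end{equation}
Next let $W'=W\cap v^\perp$. Conditioning on the value of $v\tr(X+Y)$, and using $2^{-n}\le q$, gives
\begin{equation}\label{eq:M}
q^{-\rk_W\Xi}\,|(\sM_v\Phi)_W(X,\Xi)|\le|\cB|\,q^{-\rk_{W'}\Xi}\max_{X'}|\Phi_{W'}(X',\Xi)| .
\end{equation}
In particular $\|\sM_v\Phi\|\le|\cB|\,\|\Phi\|$.

Define
\[
G'=\prod_a(1-\sN_a)\,G,\qquad G^{(m)}=\prod_v(1-\sM_v)\,G' .
\]
Both are $\GL(m,2)$-invariant. If $\Xi$ is not balanced on $W$, then $G'_W=0$. If it is balanced, then \eqref{eq:N} and Lemma \ref{lem:kirk} give $|G'_W-G_W|=O(\tau\Lambda^{2^r})\,q^{\rk_W\Xi}$. So $\|G'\|=O(1)$, and $G'=G+o(1)$ pointwise.

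Now fix $v$, and put $\Phi=\prod_{a\perp v}(1-\sN_a)G$. Then $\sM_v\Phi=0$, because $\sM_vG=0$. For $W'\le v^\perp$, both $G'_{W'}$ and $\Phi_{W'}$ vanish unless $\Xi$ is balanced on $W'$. If it is balanced, they differ by $O(\tau\Lambda^{2^r})\,q^{\rk_{W'}\Xi}$, by \eqref{eq:N}. Applying \eqref{eq:M} to $G'-\Phi$ gives $\|\sM_vG'\|=O(|\cB|\tau\Lambda^{2^r})$. Therefore
\[
\|G^{(m)}-G'\|=O\big(|\cB|^{2^r}\tau\Lambda^{2^r}\big)=o(1),
\]
by the choice of $A$. The lemma follows.
\end{proof}

\subsection{The feasible solution}

\begin{proof}[Proof of Theorem \ref{thm:fixed}(2)]
Let $\ve>0$ be a small constant depending on $r$, and let $G^{(0)}=1$. For $X\in\F^{r\times n}$ of rank $m$, let the rows of $X'$ be a basis of its row space, and put
\[
F(X)=(\ve/\Lambda)^m\,G^{(m)}(X').
\]
Then $(C1)$, $(C3)$ and $(C4)$ hold, and $\sum F=\Omega(q^{-r})=\Omega(2^{rRn})$.

For $(C2)$, write $X=(Y,U)$, where $Y$ consists of the $j$ rows to be transformed. We must show that $\sum_YF(Y,U)\chi_\Xi(Y)\ge0$. Let $U'$ be a basis of the row space of $U$, with $m$ rows. We may assume $G^{(m)}(U')\ne0$, since otherwise every term vanishes.

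For each subspace $T\le\F^j$, of dimension $t$, fix a $j\times t$ matrix $A_T$ whose columns are a basis of $T$. Every $Y$ can be written as $A_TY'+DU'$ with the rows of $(Y',U')$ independent. This is possible for a unique $T$, and then in exactly $2^{tm}$ ways. Since $G^{(m+t)}$ vanishes on dependent rows, we may let $Y'$ range freely. The sum over $D\in\F^{j\times m}$ gives a common factor, equal to $0$ or $2^{jm}$. So it suffices to show that
\[
\sum_T2^{-tm}(\ve/q)^t\ \E_{Y'}\big[G^{(m+t)}(Y',U')\,\chi_{A_T\tr\Xi}(Y')\big]\ge0 .
\]

Let $T_0=\{a:a\tr\Xi=0\}$, of dimension $t_0$. The term of $T_0$ has a trivial character. It is $\Omega((\ve/q)^{t_0})$, because $G^{(m+t_0)}(Y',U')\ge2^{-2^r}$ with probability at least $1-2^{r-n}|\cB|$. By Lemma \ref{lem:Gm}, the term of any $T$ is $O(\ve^tq^{-\dim(T\cap T_0)})$. The constants here do not depend on $\ve$. Relative to the term of $T_0$, the term of $T$ is thus $O(\ve)$ if $T\supsetneq T_0$, and $O(q\ve^{-r})$ if $T\not\supseteq T_0$. For small $\ve$ and large $n$, the term of $T_0$ dominates.
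\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} O. Alrabiah and V. Guruswami, Binary code rate bounds via classical--quantum channels, arXiv:2608.09347, 2026.
\bibitem{BE} W. Bergweiler and A. Eremenko, Distribution of zeros of polynomials with positive coefficients, \emph{Ann. Acad. Sci. Fenn. Math.} 40 (2015), 375--383.
\bibitem{CJJ1} L. N. Coregliano, F. G. Jeronimo and C. Jones, A complete linear programming hierarchy for linear codes, ITCS 2022; arXiv:2112.09221.
\bibitem{CJJ2} L. N. Coregliano, F. G. Jeronimo and C. Jones, Exact completeness of LP hierarchies for linear codes, arXiv:2211.01248, 2022.
\bibitem{CJJLL} L. N. Coregliano, F. G. Jeronimo, C. Jones, N. Linial and E. Loyfer, Higher-order Delsarte dual LPs: lifting, constructions and completeness, ITCS 2026; arXiv:2501.04854.
\bibitem{DA} V. De Angelis, Asymptotic expansions and positivity of coefficients for large powers of analytic functions, \emph{Int. J. Math. Math. Sci.}, 2003.
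\bibitem{Del} P. Delsarte, An algebraic approach to the association schemes of coding theory, \emph{Philips Res. Rep. Suppl.} 10, 1973.
\bibitem{DS} D. L. Donoho and P. B. Stark, Uncertainty principles and signal recovery, \emph{SIAM J. Appl. Math.} 49 (1989), 906--931.
\bibitem{GJL} W. Gay, F. G. Jeronimo and L. Liu, The honeycomb framework for code bounds, arXiv:2608.20287, 2026.
\bibitem{Gow} W. T. Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001), 465--588.
\bibitem{Kir} J. G. Kirkwood, Statistical mechanics of fluid mixtures, \emph{J. Chem. Phys.} 3 (1935), 300--313.
\bibitem{LL} E. Loyfer and N. Linial, New LP-based upper bounds in the rate-vs.-distance problem for binary linear codes, arXiv:2206.09211, 2022.
\bibitem{LL2} E. Loyfer and N. Linial, Linear programming hierarchies in coding theory: dual solutions, arXiv:2211.12977, 2022.
\bibitem{MRRW} R. J. McEliece, E. R. Rodemich, H. Rumsey and L. R. Welch, New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities, \emph{IEEE Trans. Inform. Theory} 23 (1977), 157--166.
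\bibitem{OAI} OpenAI, \emph{Ten Advances in Mathematics and Theoretical Computer Science}, Chapters 1 and 2, 2026.
\bibitem{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem{Sal1} A. Salmon, The half-rate linear programming bound for binary codes is $\frac12-\frac1\pi$, arXiv:2609.03736, 2026.
\bibitem{Sal2} A. Salmon, The rate of the Delsarte bound for binary codes and spheres, arXiv:2610.21263, 2026.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Proofs for Section \ref{sec:delsarte}}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:angle}]
Regard $v$ as a function of $\zeta=z^2$. It is harmonic off the negative real axis. For $0<\varphi<\pi$, the function $v(e^{2i\varphi}\bar\zeta)-v(\zeta)$ is therefore subharmonic on the half-disc $\varphi-\pi<\arg\zeta<\varphi$. It vanishes on the diameter. It is nonpositive on the arc, because the reflected point is farther from $1$. So it is nonpositive on the half-disc, which proves the lemma.
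\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:u}]
Call the functions in the definition of $u_R$ competitors. By the maximum principle, \eqref{eq:obstacle} is equivalent to
\[
v(z)\le\min\big\{(\log|z|)^+,\ \log\max(|1+z|,|1-z|)-c\big\}\quad\text{on }\C .
\]
The right side is Lipschitz. So the regularized supremum is a competitor, and so are its mollifications at scale $\ve$ after subtracting $O(\ve)$. Hence $u_R$ is continuous and subharmonic. By Poisson modification, it is harmonic away from the points where equality holds in \eqref{eq:obstacle}. The symmetries and the formula for $u_R^*$ follow from those of the problem.

(1) The function $\log|1-p_R+p_Rz|$ is a competitor, and it meets the constraints at $0$ and $1$.

(2) On a component of $\{s\in(0,1):V(s)<0\}$, the function $V$ is concave and vanishes at the left end. So it is decreasing there, and the component extends to $1$. Next, $\log|(1+e^{-i\theta}z)/2|$ vanishes at $e^{i\theta}$, and is a competitor when $1+\sin\theta\le4^R$. This gives the lower bounds on $\theta_R$. The upper bound follows from $0\le\log|1+e^{i\theta_R}|-c$.

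(3) By Lemma \ref{lem:angle}, $u_R(t)$ is the maximum of $u_R$ on $|z|=t$, so it is convex in $\log t$. On $(0,1)$ it is analytic, bounded and nonconstant, hence strictly convex.

(4) By reflection, $u_R$ continues harmonically from the inside across the arc $|\theta|<\theta_R$. So $\omega_R$ is analytic there. On $[0,\theta_R)$ it is nondecreasing by Lemma \ref{lem:angle}. It is at most $1/2$ by subharmonicity, since the outer derivative is $1-\omega_R$. By (1), $\omega_R(0)\le p_R<1/2$. Analyticity now forces $\omega_R<1/2$ on $[0,\theta_R)$.

Let $R<1/2$, so that $\sin\theta_R<1$. If $\omega_R$ did not tend to $1/2$, the density of $\mu$ would be bounded below just to the left of $\sin\theta_R$. Then $V'(s)\to+\infty$ as $s\downarrow\sin\theta_R$, contrary to (2).

For $R=1/2$, part (2) and duality give $V(s)=(\log|s|)^+$ on $\R$. Poisson's formula yields
\[
1-2\omega_{1/2}(\theta)=\frac{\cot\theta}\pi\log\frac{1+\sin\theta}{1-\sin\theta}.
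\]
This tends to $0$ at $\pi/2$, and to $2/\pi$ at $0$.

(5) A convex combination of $u_{R_1}$ and $u_{R_2}$ is a competitor for the corresponding combination of rates, and vanishes at $1$. So $\Delta$ is convex. We have $0<\Delta(R)\le p_R$, so $\Delta(R)\to0$ as $R\to1$, and $\Delta$ is strictly decreasing. Also
\[
\Delta(R)\log t\le u_R(t)\le\log\frac{1+t}2+R\log2\qquad(0<t<1),
\]
so $\Delta(R)\to1/2$ as $R\to0$. Finally, $V_R-V_{1/2}$ is bounded and harmonic in the upper half-plane, and vanishes at $0$. It is at most $0$ on $[-1,1]$, and at most $(2R-1)\log2$ on the rest of $\R$. Its normal derivative at $0$ equals $2\Delta(\frac12)-2\Delta(R)$, and is therefore at most $\frac2\pi(2R-1)\log2$. This is \eqref{eq:tangent}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Fix a small $\ve$. Choose $s_1,\dots,s_N\in[\ve,1/\ve]$ so that the points $\pm s_i$ equidistribute according to the measure of $v_\ve$ as $N\to\infty$. Put
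\[
P_0(z)=C^N\prod_{i=1}^N\big((1-z^2)^2+4s_i^2z^2\big),\qquad D_N=\frac1{4N}\log|P_0|-v_\ve .
\]
The $i$-th factor equals $-4z^2(s^2-s_i^2)$. So for a suitable $C>0$, we have $D_N\to0$ uniformly on a neighborhood of $[-1,1]$. There $D_N$ is a harmonic function of $z^2$, invariant under conjugation. By Hartogs' lemma, $D_N\le o(1)$ on the closed disc. Together these give
\[
D_N(te^{i\theta})-D_N(t)\le o(1)\,t^2\sin^2\theta\qquad(t\le1).
\]
On the other hand, $\log(1+t^2)-\log|1+t^2e^{2i\theta}|\ge\frac12t^2\sin^2\theta$. So $P=P_0\cdot(1+z^2)^{\lceil\ve N\rceil}$ satisfies part 2 for large $N$. It satisfies part 1 if $\ve$ is small, where the symmetry $z\mapsto1/z$ handles $|z|>1$. Up to a constant, $P^*$ has the same form with $1/s_i$ in place of $s_i$, so the same argument applies to it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:saddle}]
For small $\theta$, uniformly in $t\le1$,
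\[
\log T(te^{i\theta})=\log T(t)+i\theta w/m-\tfrac12b(t)\theta^2+O(t|\theta|^3).
\]
The hypothesis gives $b(t)\asymp t$. It follows that $T'(0)>0$ and $w\asymp mt$. Substitute $\theta=\varphi/\sqrt{mb(t)}$. The hypothesis supplies a Gaussian majorant, so as $w\to\infty$ the integral in the lemma equals
\[
(1+o(1))\,\frac{Q(t)T(t)^{m-1}t^{-w}}{\sqrt{2\pi m\,b(t)}} .
\]
This proves the claim when $w$ exceeds a constant. For bounded $w$ we have $t\asymp1/m$, and the integral is the full coefficient of $z^w$. That coefficient is asymptotic to $Q(0)T(0)^{m-1}(mT'(0)/T(0))^w/w!$, which has the same order as $T(t)^mt^{-w}$.
\end{proof}

\subsection{A Numerical Inequality}\label{app:num}

We verify \eqref{eq:split} in the primal case, where $\frac14<R<\frac12$. Put
\[
\tau=\min(\tan\vartheta,\cot\vartheta),\qquad\varphi=\log_2(\cos\vartheta+\sin\vartheta)=\log_2\frac{1+\tau}{\sqrt{1+\tau^2}}\le\frac12 .
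\]
We need $\Delta(R_1)+\Delta(R_2)<2\Delta(R)$ and
\begin{equation}\label{eq:factor}
2^{R_2-2R}\max\Big\{\frac{2^{R_1}}{\sqrt{1+\tau^2}},\ 2^\varphi\Big\}<1 .
\end{equation}
If $\varphi<R$, take $R_1=R$ and $R_2$ slightly above $R$.

Suppose that $\varphi\ge R$. Lemma \ref{lem:u}(2) gives $\sin\vartheta>0.41$ and $(1+\cos\vartheta)(\cos\vartheta+\sin\vartheta)^2\ge2$. If $\cot\vartheta\le0.29$, this product is at most $1.29\cdot1.54<2$. Hence $\tau>0.29$.

Put $R_1=\log_2(1+\tau)\in[R,1]$ and $R_2=2R-\varphi\in(\frac12-\varphi,\frac12)$. The left side of \eqref{eq:factor} then equals $1$. Extend $\Delta$ continuously to $[0,1]$. It suffices to prove $\Delta(R_1)+\Delta(R_2)<2\Delta(R)$, since we can then decrease $R_1$ and $R_2$ slightly.

Let $D$ be the left side of \eqref{eq:tangent} minus its right side. It is convex and nonnegative, with $D(\frac12)=0$, $D(0)<0.098$ and $D(1)<0.039$. The first bound of \cite{MRRW} states that $\cR_1(\frac12-\sqrt{x(1-x)})\le H_2(x)$ for $0<x<\frac12$, where $H_2$ is the binary entropy. Since $H_2(0.017)<1/8$, it gives $\Delta(\frac18)<0.3708$ and $D(\frac18)<0.024$. By convexity,
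\[
D(R_1)\le D(R)+0.078\,(R_1-\tfrac12)^+,\qquad D(R_2)\le0.024+0.6\,(\varphi-\tfrac38)^+ .
\]
Also $R_1+R_2-2R=\frac12\log_2(1+\tau^2)$. Therefore
\[
2\Delta(R)-\Delta(R_1)-\Delta(R_2)\ge\frac{\log(1+\tau^2)}\pi-0.024-0.6\,(\varphi-\tfrac38)^+-0.078\,(R_1-\tfrac12)^+ .
\]
If $0.29<\tau\le0.39$, both positive parts vanish, and the right side exceeds $0.025-0.024>0$. If $\tau>0.39$, then $\varphi>0.372$ and $R_1>0.47$. Bounding the positive parts by $\varphi-0.372$ and $R_1-0.47$, we see that the right side is at least
\[
0.75\log(1+\tau^2)-0.98\log(1+\tau)+0.235 .
\]
This function is convex on $[0,1]$. At $\tau=0.55$ its value exceeds $0.003$ and its derivative lies in $(0,0.002)$. So it is positive on $[0,1]$, which completes the verification.

\end{document}
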